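# Minkowski–Odlyzko bounds for Artin conductors, without Artin's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that all but finitely many irreducible Artin representations $\rho$ of $\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$ have conductor at least $7.94^{\dim\rho}$. In particular, only finitely many have a given conductor, with no restriction on the dimension. Exponential growth was previously known under Artin's conjecture, and the best base was $6.69$ even assuming the Riemann hypothesis as well. The proof rests on a divisibility relation between conductors and discriminants that is uniform over all finite groups, holds at wild primes, and has an optimal exponent.

## 1. Results

Write $f(\rho)$ for the conductor of an Artin representation over $\mathbf Q$, and $\delta(\rho)=f(\rho)^{1/\dim\rho}$ for its root conductor. Write $\mathrm{rd}(K)$ for the root discriminant of a number field. Put
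$$\alpha=\liminf_{[K:\mathbf Q]\to\infty}\mathrm{rd}(K),\qquad \alpha_{\rm Art}=\liminf_{\rho\text{ irreducible},\ \dim\rho\to\infty}\delta(\rho).$$

### Previous results

Minkowski proved $\alpha>1$. The work of Odlyzko and Serre gives $\alpha\ge 4\pi e^\gamma=22.38\ldots$, and $\alpha\ge 8\pi e^\gamma=44.76\ldots$ under GRH for Dedekind zeta functions [Od2].

The corresponding general results for Artin conductors are conditional.

- Assuming Artin's holomorphy conjecture, Odlyzko [Od1] proved exponential lower bounds, which Pizarro-Madariaga [PM1] improved. This method gives $\alpha_{\rm Art}\ge4.73$, and $\alpha_{\rm Art}\ge 6.69$ if GRH is also assumed [JR2, §3]. These are the square roots of the constants for fields.
- Assuming both conjectures, Jones and Roberts reach $44.76$ for certain families of Galois types [JR2, last section].
- There are finitely many Artin representations of given conductor and dimension [ABCZ]. Without fixing the dimension, this was known under Artin's conjecture; see [Ch, §1]. The conditional bound $\dim\rho\ll\log f(\rho)$ is used, for example, in [FJ, Lemma 4.1].

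In the other direction, $\alpha_{\rm Art}<\infty$ [PM2].

### New results

Let $\mathcal C_R$ be the class of finite groups with no composition factor of Lie type of rank greater than $R$. It allows all cyclic, alternating and sporadic composition factors. For a class $\mathcal C$, define $\alpha(\mathcal C)$ and $\alpha_{\rm Art}(\mathcal C)$ by requiring the Galois group of the normal closure of $K$, or the image of $\rho$, to lie in $\mathcal C$.

**Theorem 1.**

(a) *We have $\alpha^{2/3}\le\alpha_{\rm Art}\le\alpha$. All but finitely many irreducible Artin representations over $\mathbf Q$ satisfy*
$$f(\rho)\ge 7.94^{\dim\rho}.$$
*Under GRH for Dedekind zeta functions, $7.94$ may be replaced by $12.6$.*

(b) *There is an absolute constant $c>1$ such that $f(\rho)\ge c^{\dim\rho}$ for every Artin representation over $\mathbf Q$ without trivial constituent. Only finitely many such representations have a given conductor.*

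(c) *If $\mathcal C$ is $\mathcal C_R$ or the class of solvable groups, then $\alpha_{\rm Art}(\mathcal C)=\alpha(\mathcal C)$. For images in $\mathcal C$, the bases in (a) therefore improve to $22.38$ and $44.76$.*

The proof uses no Artin $L$-functions. Jones and Roberts [JR1] obtain relations among discriminants, valid at wild primes, from pointwise inequalities between characters of a given group. They call this the *broad method*. We prove such an inequality for all groups at once.

For an operator $g$ of finite order on a complex vector space $V\neq0$, let $\tau_V(g)=\operatorname{tr}(g)/\dim V$. Let $t_V(g)\in\mathbf Q$ be the mean of the Galois conjugates of $\tau_V(g)$. Equivalently, it is the mean of $\tau_V$ over the generators of $\langle g\rangle$.

For a finite nonempty $G$-set $X$, let $\mu_X(g)$ be the proportion of points moved by $g$. Call $X$ **$\theta$-good** for a representation $V$ of $G$ if
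$$1-t_V(g)\ \ge\ \theta\,\mu_X(g)\qquad\text{for all }g\in G.\tag{1}$$

**Theorem 2.** *Let $D\geq 3$ be an integer.*

(a) *Let $0<\theta<2/3$. There is $n_0=n_0(\theta,D)$ such that every irreducible complex representation of dimension at least $n_0$, of any finite group $G$, has a $\theta$-good $G$-set whose orbits all have at least $D$ points.*

(b) *For $G\in\mathcal C_R$ the same holds for every $0<\theta<1$, with $n_0$ depending also on $R$.*

(c) *Statement (a) is false for every $\theta>2/3$.*

**Corollary 3.** *Let $V$ and $X$ be as in Theorem 2(a) or (b). Let $F$ be a local or global number field, with a continuous homomorphism $\mathrm{Gal}(\overline F/F)\to G$. Let $K_X$ be the étale $F$-algebra attached to $X$. Then*
$$\mathfrak d_{K_X/F}^{\ \theta/|X|}\quad\text{divides}\quad\mathfrak f(V)^{1/\dim V}.$$

The proof of Theorem 2 uses the classification of finite simple groups. I have not computed $n_0$ or $c$, and I do not prove that $\alpha_{\rm Art}=\alpha$. The failure in Theorem 2(c) occurs at an involution, so the exponent $2/3$ is already forced by tame ramification.

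## 2. Deduction of the arithmetic results

*Proof of Corollary 3.* Averaging (1) over a subgroup $H\le G$ gives
$$\frac{\operatorname{codim}V^H}{\dim V}\ \ge\ \theta\,\frac{\operatorname{codim}\mathbf C[X]^H}{|X|}.$$
The conductor exponent of $V$ at a prime is $\sum_{i\ge0}[G_0:G_i]^{-1}\operatorname{codim}V^{G_i}$, where the $G_i$ are the ramification groups. Apply the inequality to each $G_i$, and use $\mathfrak f(\mathbf C[X])=\mathfrak d_{K_X/F}$. ∎

*Proof of Theorem 1.* Let $\rho$ be irreducible of dimension at least $n_0$, with image $G$. Then $K_X$ is a product of fields of degree at least $D$. By Corollary 3, one of them satisfies $\delta(\rho)\ge\mathrm{rd}(K)^\theta$, and its Galois group is a quotient of $G$. Letting $D\to\infty$ and $\theta\to2/3$ or $1$, we obtain
$$\alpha_{\rm Art}\ge\alpha^{2/3},\qquad \alpha_{\rm Art}(\mathcal C)\ge\alpha(\mathcal C).$$

Now let $1<\beta<\alpha_{\rm Art}$. The irreducible $\rho$ with $\delta(\rho)<\beta$ have bounded dimension and conductor, so there are finitely many by [ABCZ]. Each occurs in a transitive permutation representation with multiplicity at most $\dim\rho$. Hence $|d_K|\ge\beta^{[K:\mathbf Q]-O(1)}$ for all number fields $K$, and $\alpha\ge\beta$. The same argument works within $\mathcal C$. Since $22.38^{2/3}>7.94$ and $44.76^{2/3}>12.6$, this proves (a) and (c).

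Each of the finitely many nontrivial exceptions in (a) has $\delta(\rho)>1$, by Minkowski's theorem. Multiplicativity of conductors gives the constant $c$, and [ABCZ] then gives the finiteness in (b). ∎

## 3. Tools

### Quoted results

- **(Q1)** [Gl] Let $L$ be quasisimple of Lie type over $\mathbf F_q$. For nontrivial irreducible $U$ and noncentral $x\in L$, we have $|\tau_U(x)|\to0$ uniformly as $q\to\infty$.
- **(Q2)** [LST, Theorem 1.2.1] Let $L$ be a quasisimple classical group over $\mathbf F_q$, spin groups included. For nontrivial irreducible $U$, we have $|\tau_U(x)|\le q^{-\sqrt{\nu(x)}/481}$. Here $\nu(x)=\min_{\lambda\in\overline{\mathbf F}_q}\operatorname{rk}(x-\lambda)$ on the natural module.
- **(Q3)** [LaS] For $\sigma\in S_s$ without fixed points and $\chi$ irreducible, $|\chi(\sigma)|\le\chi(1)^{1/2+o(1)}$ uniformly as $s\to\infty$.
- **(Q4)** (Gowers; see [NP]) If all nontrivial representations of a finite group $\Gamma$ have dimension at least $d$, and $T\subseteq\Gamma$ has $|T|>|\Gamma|/d^{1/3}$, then $T^3=\Gamma$.
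- **(Q5)** [LiS, Theorem 1.1] If $T$ is a conjugation-invariant subset of a nonabelian finite simple group $S$ and $|T|>1$, then $T^j=S$ for some $j=O(\log|S|/\log|T|)$.

We also use standard facts about nonabelian finite simple groups $S$; see [KL, Chapters 2 and 5] and [AG].

- $S$ is generated by two elements.
- The least index of a proper subgroup, and the least degree of a nontrivial projective representation, tend to infinity with $|S|$.
- For Lie type of rank at most $R$, that index is at least $|S|^{\eta(R)}$, with $\eta(R)>0$.
- For classical groups over $\mathbf F_q$ with natural module $E$, it is at least $c_q|E|$, with $c_q>0$.

### Elementary observations

Since $\mu_X(g)$ depends only on $\langle g\rangle$, inequality (1) follows if $1-|\tau_V|\ge\theta\mu_X$ on $G$. By convexity, $b^x\le1-(1-b)x$ on $[0,1]$. Therefore
$$\text{if }\ |\tau_V|\le b^{\mu_X}\text{ on }G\ \text{ with }0<b\le1-\theta,\ \text{ then $X$ is $\theta$-good.}\tag{2}$$

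Considering $y\le1/4$ and $y\ge1/4$ separately gives
$$1-\min(\tfrac12,\sqrt y)\ge\tfrac23(1-y)\qquad(0\le y\le1).\tag{3}$$

Write $[h,x]=hxh^{-1}x^{-1}$. If $L\le GL(U)$ is finite and irreducible and $h$ has finite order, Schur's lemma gives
$$|\tau_U(h)|^2=\frac1{|L|}\sum_{x\in L}\tau_U([h,x]).\tag{4}$$

**Tensor splitting.** Suppose that $h\in GL(V)$ has finite order and normalizes a unital subalgebra isomorphic to $\mathrm{End}(W)$. Then $V=W\otimes W'$ and $h=h_1\otimes h_2$, with both factors of finite order. Diagonalizing $h_2$ splits $V$ into $h$-stable copies of $W$. On each copy, $h$ acts as a root of unity times $h_1$.

**Lemma 4.** *Let $N\le GL(V)$ be finite, with scalar centre, and suppose $E=N/Z(N)$ is an elementary abelian $r$-group. Let $h$ have finite order and normalize, but not centralize, $N$. Put $y=|C_E(h)|/|E|$. Then*
$$|\tau_V(h)|\le\sqrt y,\qquad t_V(h)\le\min(\tfrac12,\sqrt y),$$
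*and $\tau_V(h)=0$ if $y=1$.*

*Proof.* Coset representatives of $E$ are eigenvectors for conjugation by $N$, with distinct characters. They therefore form a basis for the span of $N$, and this algebra has scalar centre. So it is isomorphic to $\mathrm{End}(W)$, where $d=\dim W$ satisfies $d^2=|E|$. By tensor splitting we may assume $V=W$.

Computing the trace of conjugation by $h$ in this basis gives
$$|\operatorname{tr}h|^2=\sum_{x\in C_E(h)}[h,x].$$
The summand is a character of $C_E(h)$, and it is nontrivial if $y=1$. Thus $|\tau(h)|^2\in\{0,y\}$, with value $0$ if $y=1$. The same holds for the Galois conjugates of $\tau(h)$. It remains to prove $t(h)\le1/2$ when $y=1/r$, $r\in\{2,3\}$ and $\tau(h)\ne0$.

In these cases $h-1$ has rank one on $E$, so $h^2$ (for $r=2$) or $h^6$ (for $r=3$) is trivial on $E$. Hence $h^4$, respectively $h^{18}$, is scalar. Up to a root of unity, $\operatorname{tr}h$ is then an element $\beta$ of $\mathbf Z[i]$, respectively $\mathbf Z[\zeta_9]$, with $\beta\bar\beta=d^2/r$.

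Put $\omega=i$, respectively $\zeta_3$. Each ring has just one prime above $r$. By Kronecker's theorem, $\beta$ is a root of unity times $d(1-\omega)/r$. So
$$\tau(h)=(\xi-\xi\omega)/r$$
for a root of unity $\xi$. The mean of the conjugates of a root of unity has absolute value $1$ for $\pm1$, is $0$ for $\pm i$, and has absolute value at most $1/2$ otherwise. Thus $t(h)\le1/2$ for $r=2$, and $t(h)\le(1+\frac12)/3=1/2$ for $r=3$. ∎

## 4. Almost simple groups

In this section $L\le GL(U)$ is finite, irreducible and quasisimple, and $S=L/Z(L)$. The letter $h$ denotes an element of finite order in $GL(U)$ normalizing $L$. Such an element acts trivially on $S$ only if it is scalar.

**Proposition 5.** *Fix $0<\theta<2/3$, or fix $0<\theta<1$ and $R$ and assume $S\in\mathcal C_R$. If $|S|$ is large enough, there is an $\mathrm{Aut}(S)$-set $X$ without $S$-fixed points such that $1-t_U(h)\ge\theta\mu_X(h)$ for all $h$.*

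There are three cases: Lie type over a large field, alternating groups, and classical groups of large rank over a bounded field. Only the last needs $\theta<2/3$.

### 4.1. Lie type over a large field

For nonscalar $h$, the proportion of $x\in L$ with $[h,x]$ central is $[S:C_S(h)]^{-1}$. By (4) and (Q1), $\tau_U(h)\to0$ uniformly as $q\to\infty$. Take $X=\mathrm{Aut}(S)$ with the translation action.

### 4.2. Alternating groups

Let $S=A_m$ with $m$ large, so that $L=A_m$ or $2.A_m$. Take $X=\{1,\dots,m\}$. Suppose that $h$ induces a permutation $\sigma$ moving $s>0$ points. We prove
$$1-|\tau_U(h)|\ge\theta s/m.\tag{5}$$

**Permutations without fixed points.** Let $\varepsilon_m$ be the supremum of $|\tau_U(h)|$ over all $L,U,h$ with $s=m$. We claim that $\varepsilon_m\to0$.

The group $A=A_m\langle\sigma\rangle$ acts on $\mathrm{End}(U)$ with normalized character $|\tau_U|^2\geq0$. Induce this representation to $S_m$. The resulting normalized character is at least $|\tau_U(h)|^2/2$ at $\sigma$. Its linear constituents make up a proportion $(\dim U)^{-2}$ of its dimension. Applying (Q3) to the other constituents proves the claim.

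Fix $s_0\ge8$ such that $(1-\varepsilon_s)(1-2/s)\ge\theta$ for all $s\ge s_0$.

**The case $s\ge s_0$.** Let $L_s\le L$ be the preimage of the alternating group on the support of $\sigma$. Put $p_s=\dim U^{L_s}/\dim U$. The element $h$ permutes the $L_s$-isotypic components of $U$. Tensor splitting on the nontrivial stable components gives
$$1-|\tau_U(h)|\ge(1-\varepsilon_s)(1-p_s).$$
If $L=2.A_m$, then $p_s=0$, and so
$$1-|\tau_U(h)|\ge\theta.\tag{6}$$

If $L=A_m$, put $p_j=\dim U^{A_j}/\dim U$ for $2\le j\le m$. Take a set $J$ of size $j\geq2$ and two points $a,b$ outside it. The invariants of $A_{J\cup\{a\}}$ and of $A_{J\cup\{b\}}$ both lie in $U^{A_J}$. Their intersection is the space of invariants of $A_{J\cup\{a,b\}}$. Hence $2p_{j+1}-p_{j+2}\le p_j$, so $p_j$ is convex in $j$. Since $p_2=1$ and $p_m=0$,
$$1-p_s\ge\frac{s-2}{m-2}.$$
This proves (5).

**The case $s<s_0$.** Choose $k$ with $s_0\le ks\le2s_0$, and assume $m\ge4s_0$. Let $\sigma'=\sigma_1\cdots\sigma_k$ be a product of conjugates of $\sigma$ with disjoint supports. We claim that every normalized character $\phi$ of $A$ satisfies
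$$1-|\phi(\sigma')|\le k(1-|\phi(\sigma)|).\tag{7}$$

All the $\sigma_i^{\pm1}$ are conjugate to $\sigma$ in $A$, so $\phi(\sigma)$ is real. Write $\phi(\sigma)=e|\phi(\sigma)|$ with $e=\pm1$. Similarly, all the products $\prod\sigma_i^{\pm1}$ are conjugate to $\sigma'$. Let $(\zeta_1,\dots,\zeta_k)$ be the eigenvalues of the $\sigma_i$ on a random vector of a common eigenbasis, and put $x_i=e\operatorname{Re}\zeta_i$. Then $x_i$ has mean $|\phi(\sigma)|$, and $\prod x_i$ has mean $e^k\phi(\sigma')$. Now (7) follows from the inequality $1-\prod x_i\le\sum(1-x_i)$, valid on $[-1,1]^k$.

If $L=A_m$, extend $U$ to $A$, so that $h$ is a scalar multiple of $\sigma$. Then (7), together with (5) for $\sigma'$, gives (5) for $\sigma$.

If $L=2.A_m$, apply (7) to $\mathrm{End}(U)$ and use (6) for $\sigma'$. This gives $k(1-|\tau_U(h)|^2)\ge\theta$, so
$$1-|\tau_U(h)|\ge\theta/(2k)\ge\theta s/m.$$

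### 4.3. Classical groups of large rank

Fix $q$. Let $E$ be the natural module, of large dimension $n$ over $\mathbf F=\mathbf F_q$ (over $\mathbf F=\mathbf F_{q^2}$ in the unitary case). Let $\Omega=\Omega(E)$ denote the perfect linear, unitary, symplectic or orthogonal group on $E$. In odd orthogonal dimension we take $q$ odd.

The group $L$ is a quotient of $\widetilde\Omega$, which is the spin group for orthogonal groups in odd characteristic and is $\Omega$ otherwise. Automorphisms of $S$ lift to both $\Omega$ and $\widetilde\Omega$. Unipotent subgroups of $\Omega$ lift uniquely to $\widetilde\Omega$, and so act on $U$.

**Lemma 6.** *Fix $q$ and $0<\varepsilon<1$, and let $n$ be large. Suppose that $h$ is nonscalar and $|\tau_U(h)|\ge\varepsilon$. Then $h$ acts on $S$ as conjugation by some $g\in GL(E)$ such that, with $y=|\mathbf F|^{-\operatorname{rk}(g-1)}\le\frac12$,*
$$t_U(h)\le\min(\tfrac12,\sqrt y)+\varepsilon.$$
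*In the orthogonal case, $|\tau_U(h)|\le y+\varepsilon$.*

The first step uses an almost invariant graph, as in [KP]. The later steps follow Gluck's idea of restricting to unipotent radicals [Gl].

*Proof.* Choose an integer $B$ with $q^{-\sqrt B/481}\le\varepsilon^2/2$.

**Step 1: finding $g$.** Let $\varphi$ be the automorphism of $\Omega$ induced by $h$. By (4) and (Q2), the set
$$T=\{x\in\Omega:\nu(\varphi(x)x^{-1})\le B\}$$
has density at least $\varepsilon^2/2$. By (Q4), $T^3=\Omega$. The function $\nu$ is subadditive and invariant under conjugation. So for every $x\in\Omega$ there is $\lambda(x)\in\overline{\mathbf F}^\times$ with
$$\operatorname{rk}(\varphi(x)-\lambda(x)x)\le3B.$$
For $n>9B$ this forces $\lambda$ to be a homomorphism. Hence $\lambda=1$.

Let $\Omega$ act on $E\oplus E$ by $x(v,w)=(xv,\varphi(x)w)$, and let $\Delta$ be the diagonal. For subspaces put
$$d(W,W')=\dim W+\dim W'-2\dim(W\cap W').$$
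Then $d(\Delta,x\Delta)\le6B$ for all $x$. Let $\Phi(W)$ be the mean of $d(W,x\Delta)$ over $x\in\Omega$. This function is $\Omega$-invariant and satisfies
$$\Phi(W+W')+\Phi(W\cap W')\le\Phi(W)+\Phi(W').$$
Its minimizers are therefore closed under sums, so the largest minimizer $\Delta_0$ is invariant. It follows that
$$d(\Delta_0,\Delta)=\Phi(\Delta_0)\le\Phi(\Delta)\le6B<n.$$

Both summands of $E\oplus E$ are irreducible, so $\Delta_0$ is the graph of an isomorphism $g$. Thus $\varphi(x)=gxg^{-1}$ and $0<\operatorname{rk}(g-1)\le3B$. If $E$ carries a form, then $g$ scales it, because $g$ normalizes $\Omega$. As $g$ fixes a subspace of codimension at most $3B$ pointwise, it is an isometry.

**Step 2: a filtration of $U$.** Put $k=2B+1$. For large $n$ we can choose $g$-stable decompositions
$$E_0=E,\qquad E_{i-1}=E_i\oplus P_i\quad(1\le i\le k),$$
with $g$ trivial on each $P_i$. In the linear case, $P_i=\langle f_i\rangle$ is a line. Otherwise $P_i=\langle e_i,f_i\rangle$ is a hyperbolic plane orthogonal to $E_i$.

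Let $Q_i\le\Omega(E_{i-1})$ be the unipotent radical of the stabilizer of $E_i$ in the linear case, and of $\langle e_i\rangle$ otherwise. Sending $u$ to the $E_i$-component of $uf_i$ gives an exact sequence
$$1\to Z_i\to Q_i\to E_i\to0,$$
equivariant for $g$ and $\Omega(E_i)$. We use the following standard properties.

- $Z_i$ is central, is centralized by $g$, and has order $1$ or $q$.
- $[Q_i,\Omega(E_i)]=Q_i$.
- $Q_i$ is abelian, except in the unitary case and the symplectic case with $q$ odd. In those cases $Q_i'=Z_i$, and every nontrivial character of $Z_i$ gives a nondegenerate commutator pairing on $E_i$.

The unipotent group $R_i=Q_1\cdots Q_i$ is normalized by $g$ and by $\Omega(E_i)$. Put $U_0=U$ and $U_i=U^{R_i}$. This is an $h$-stable filtration.

We have $|R_k|\ge|\mathbf F|^{k(n-2k)}$, while at most $|\mathbf F|^{2Bn}$ unipotent elements satisfy $\nu\le B$. Averaging (Q2) over $R_k$ gives
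$$\dim U_k/\dim U\le\varepsilon^2/2+o(1).\tag{8}$$

**Step 3: the graded pieces.** The $Q_i$-module $U_{i-1}/U_i$ has no trivial constituent. We treat its nonlinear and linear constituents separately.

Split the nonlinear part by the characters of $Z_i$. Each piece is $h$-stable, and Lemma 4 gives $t(h)\le\min(\frac12,\sqrt y)$ on it.

On the linear part, only the weight spaces fixed by $g$ contribute to the trace of $h$. Put $A=Q_i/Q_i'$. The multiplicity of a weight is constant on each $\Omega(E_i)$-orbit $\mathcal O$ of nontrivial characters of $A$. We claim that $g$ fixes a proportion at most $y+o(1)$ of $\mathcal O$.

Let $\psi$ be the mean of the characters in $\mathcal O$. Since $[Q_i,\Omega(E_i)]=Q_i$, the orbit is not a point, so $|\mathcal O|\ge c_q|E_i|$. By orthogonality,
$$\sum_{a\in A}|\psi(a)|^2=|A|/|\mathcal O|=O_q(1).$$
As $\psi$ is $\Omega(E_i)$-invariant, $\psi(a)=o(1)$ whenever $a$ has nonzero image in $E_i$. The proportion of $\mathcal O$ fixed by $g$ equals the mean of $\psi$ over $(g-1)A$. This subgroup maps onto $(g-1)E_i$, which has order $1/y$. The claim follows.

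So on the linear part, $\tau(h)$ and its conjugates have absolute value at most $y+o(1)$. Since $y\le\min(\frac12,\sqrt y)$, adding up the pieces and using (8) proves the first bound. In the orthogonal case there is no nonlinear part, which gives the second. ∎

To finish Proposition 5, let $X$ be the set of points and hyperplanes of the projective space of $E$. The group $\mathrm{Aut}(S)$ acts on $X$, and $S$ has no fixed point. Choose $0<\varepsilon<\frac12(\frac23-\theta)$.

The required inequality is immediate if $h$ is scalar or $t_U(h)<\varepsilon$. Otherwise, replacing $h$ by another generator of $\langle h\rangle$, we may assume $|\tau_U(h)|\ge\varepsilon$. Lemma 6 then applies, and $\mu_X(h)\le1-y+o(1)$. By (3),
$$1-t_U(h)-\theta\mu_X(h)\ge(\tfrac23-\theta)(1-y)-\varepsilon-o(1)>0.\qquad∎$$

## 5. Elements of small rank

The next lemma is needed only for Theorem 2(b). It is in the spirit of [HLS]. Write $\|g\|=\operatorname{rk}(g-1)$, and note that $\|[g,x]\|\le2\|g\|$.

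**Lemma 7.** *Fix positive integers $B,D,R$. Let $H\in\mathcal C_R$ be an irreducible subgroup of $GL(E)$, where $E=\mathbf F_r^n$. If $n$ is large, there is an $H$-set $X$, with all orbits of size at least $D$, such that $\|g\|\ge B\mu_X(g)$ for all $g\in H$.*

*Proof.* **Reduction to primitive groups.** Write $E=E_1\oplus\dots\oplus E_k$, induced from a primitive module $E_1$ of a subgroup $H_1$. If $g$ moves $s$ summands, then
$$\|g\|\ge \frac{sn}{2k}+\sum_{gE_i=E_i}\|g|_{E_i}\|.$$
If $k\ge D$, take $X$ to be the set of summands.

If $k<D$, each composition factor of $H_1$ is a composition factor of $H$ or has order at most $D!$. So $H_1\in\mathcal C_{R'}$ for some $R'=R'(R,D)$. Given a suitable set $Y$ for $E_1$, the displayed inequality shows that $H\times_{H_1}Y$ works once $n\ge2BD$.

We may therefore assume that $H$ is primitive, so its normal subgroups act homogeneously. Call $g$ *small* if $0<\|g\|\le B$. It suffices to arrange $\mu_X(g)\le1/B$ for small $g$. If there are no small elements, take $X=H$, noting that $|H|\ge n$.

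**The Fitting subgroup.** We claim that an element $z\in F(H)$ with $\|z\|\le2B$ is trivial. Let $A$ be a maximal abelian normal subgroup of $H$. By homogeneity, its nontrivial elements have $\|a\|=n$.

Put $M=C_{F(H)}(A)$. Maximality gives $Z(M)=A$. Also $M'\le A$: if $M$ had class $j\ge3$, then $A\gamma_{j-1}(M)$ would be a larger abelian normal subgroup.

Now assume $n>4B$. The commutators of $z$ with $A$ lie in $A$ and satisfy $\|\cdot\|\le4B$, so they are trivial and $z\in M$. For the same reason its commutators with $M$ are trivial. Hence $z\in A$, and so $z=1$.

**Components.** By the claim, a small element centralizes $F(H)$ and lies outside it. Since $C_H(F^*(H))\le F(H)$, it fails to centralize some component $L_1$ of $H$. Let $L_1,\dots,L_m$ be the conjugates of $L_1$, with simple quotients isomorphic to $S$. Their product acts homogeneously, so $E^{L_i}=0$. Consequently, if $x_1,\dots,x_j$ generate a group containing $L_i$, then $n\le\sum\|x_l\|$.

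Write $L_i=\langle a,b\rangle$, and let $g$ be any small element. Suppose that $g$ does not normalize $L_i$. Then $[g,a]$ and $[g,b]$ act on $L_i$ as $a^{-1}$ and $b^{-1}$ do. Together with the noncentral element $[[g,a],b]=[a^{-1},b]$ of $L_i$, they generate a group containing $L_i$. This gives $n\le8B$. So for large $n$, every small element normalizes every $L_i$.

Suppose that a small $g$ acts nontrivially on $L_i$. Let $T$ be the image in $S$ of $\{x\in L_i:\|x\|\le2B\}$. It contains the images of all $[g,x]$ with $x\in L_i$, so $|T|\ge[S:C_S(g)]$. If $T^j=S$, lifting two generators of $S$ gives $n\le4Bj$. By (Q5),
$$[S:C_S(g)]\le|S|^{O(B/n)}.\tag{9}$$
For large $n$, this excludes groups of bounded order and Lie type of rank at most $R$. Thus $S=A_l$, where $l\to\infty$ with $n$.

Let $X$ be the union of the natural $l$-point sets of the groups $L_i/Z(L_i)$. It is an $H$-set. A permutation moving $s$ points has centralizer of order at most $(l-s)!\,s^{s/2}$, hence at least $s!/(2s^{s/2})$ conjugates under $A_l$. By (9), a small element moves at most $l/B$ points of each natural set when $n$ is large. ∎

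## 6. Proof of Theorem 2(a) and (b)

We use the standard Clifford-theoretic reduction; compare [GT], which treats the unnormalized quantity $\dim V-|\operatorname{tr}g|$. We may assume that $G$ is a group of unitary operators on $V$.

### Reduction to primitive groups

Write $V=V_1\oplus\dots\oplus V_k$, induced from a primitive representation $V_1$ of a subgroup $G_1$. If $k\ge D$, take $X$ to be the set of summands. Then $|\tau_V|\le1-\mu_X$.

If $k<D$, then $\dim V_1$ is large. In case (b), $G_1\in\mathcal C_{R'}$ as in Lemma 7. Given a suitable $\theta$-good set $Y$ for $V_1$, take $X=G\times_{G_1}Y$. Both $1-t_V(g)$ and $\mu_X(g)$ are averages over the $k$ summands. A moved summand contributes $1$ to each, and on a fixed summand (1) holds. So $X$ is $\theta$-good.

### Structure of a primitive group

Assume now that $G$ is primitive, and put $Z=Z(G)$. Every normal subgroup acts homogeneously, so it spans a full matrix algebra. Every abelian normal subgroup is scalar.

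For any normal subgroup $N\supseteq Z$ we have
$$[G:C_G(N)]\le|N/Z|\cdot|N/Z|!,\tag{10}$$
because the automorphisms of $N$ trivial on $Z$ and on $N/Z$ form the group $\mathrm{Hom}(N/Z,Z)$.

Choose a maximal family $N_1,\dots,N_k$ of pairwise commuting normal subgroups such that each $N_i/Z$ is minimal normal in $G/Z$. Each $N_i$ is nonabelian, so maximality gives $C_G(N_1\cdots N_k)=Z$. Since $(\dim V)^2\le|G/Z|$, inequality (10) shows that $\prod|N_i/Z|$ tends to infinity with $\dim V$.

Cases 1 and 2 below apply when some $N=N_i$ has $|N/Z|>M$, for a sufficiently large constant $M$. Case 3 treats the remaining possibility.

### Case 1: $E=N/Z$ is a large elementary abelian $r$-group

If $r^{-1/2}\le1-\theta$, take $X=G/C_G(N)$. It has at least $|E|$ points and is $\theta$-good by Lemma 4.

Otherwise $r$ is bounded, and $E$ is an irreducible $G$-module of large dimension.

For (a), take $X=E\setminus\{0\}$. Every orbit spans $E$, so it has at least $\dim E$ points. With $y=|C_E(g)|/|E|$, Lemma 4 and (3) give
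$$1-t_V(g)\ge\tfrac23(1-y)=\tfrac23(1-|E|^{-1})\mu_X(g).$$
Thus $X$ is $\theta$-good when $|E|$ is large.

For (b), choose $B$ with $2^{-B/2}\le1-\theta$, and apply Lemma 7 to the image of $G$ in $GL(E)$. Lemma 4 gives
$$|\tau_V(g)|\le2^{-\|g\|/2}\le(2^{-B/2})^{\mu_X(g)},$$
so (2) applies.

### Case 2: $N/Z\cong S^m$ is large, with $S$ nonabelian simple

Write $N=ZL_1\cdots L_m$, with commuting quasisimple factors permuted transitively by $G$. The irreducible constituent of $V|_N$ is $U_1\otimes\dots\otimes U_m$, where all the $U_j$ have the same dimension $d\ge2$.

Suppose that $g$ moves $s$ of the factors, so that it has at most $m-s/2$ cycles on them. A unitary operator that cyclically permutes tensor factors of dimension $d$ has trace of absolute value at most $d$. By tensor splitting,
$$|\tau_V(g)|\le d^{-s/2}.\tag{11}$$
If $m\ge D$ and $2^{-m/2}\le1-\theta$, take $X$ to be the set of factors and apply (2).

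Otherwise $m$ is bounded, so $|S|$ and $d$ are large. Let $G_0$ be the kernel of the action on the factors. Let $Y$ be the set given by Proposition 5 for $L_1\le GL(U_1)$. Its orbits under $S$ have at least $D$ points. By tensor splitting, $Y$ is $\theta$-good for $V|_{G_0}$.

Take $X=G\times_{G_0}Y$. For $g\in G_0$, the number $\mu_X(g)$ is the mean of $\mu_Y$ over the $G$-conjugates of $g$, so (1) holds. For $g\notin G_0$, inequality (11) gives $t_V(g)\le1/d\le1-\theta$.

### Case 3: all $|N_i/Z|\le M$

Now $k$ is large. The spans of the $N_i$ give a factorization
$$V=W_1\otimes\dots\otimes W_k\otimes W_0,\qquad 2\le\dim W_i\le M\quad(i\geq1).$$
Every $g\in G$ is a tensor product of unitary operators $g_i$ on these factors. For $i\ge1$, the order of $g_i$ modulo scalars is bounded by (10). So there is $a=a(M)\in(0,1)$ such that $|\tau_{W_i}(g_i)|\le a$ whenever $g$ does not centralize $N_i$. If there are $s$ such indices, then $|\tau_V(g)|\le a^s$.

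For each $D$-element subset $J\subseteq\{1,\dots,k\}$, put $N_J=\prod_{i\in J}N_i$ and $X_J=G/C_G(N_J)$. Then $|X_J|\ge|N_J/Z|\ge4^D$. Let $X$ be a disjoint union of copies of the $X_J$ in which every $J$ contributes the same number of points.

The element $g$ acts trivially on $X_J$ unless $J$ contains one of its $s$ indices. Hence $\mu_X(g)\le Ds/k$, and
$$|\tau_V(g)|\le(a^{k/D})^{\mu_X(g)}.$$
For large $k$, (2) applies. This proves Theorem 2(a) and (b). ∎

## 7. Proof of Theorem 2(c)

The real Clifford group $2^{1+2m}_+.O^+_{2m}(2)$ acts on $V=(\mathbf C^2)^{\otimes m}$, and its extraspecial normal subgroup $N$ is irreducible [NRS]. Let $G$ be the preimage of $\Omega^+_{2m}(2)$, and put $Z=\{\pm1\}$ and $E=N/Z$.

Consider the involution
$$g=\mathrm{diag}(1,1,1,-1)\otimes I.$$
It normalizes $N$, and $g-1$ has rank $2$ on $E$. As this rank is even, $g\in G$. Also $1-t_V(g)=1/2$.

Let $Y$ be a transitive $G$-set with at least three points. Then $Y/Z$ has a nontrivial primitive quotient $Y'$, and $\mu_Y(g)\ge\mu_{Y'}(g)$. The minimal normal subgroup $E$ of $G/Z$ acts on $Y'$ either regularly or trivially.

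- If it acts regularly, $g$ fixes a proportion at most $|C_E(g)|/|E|=1/4$ of $Y'$.
- If it acts trivially, $Y'$ is a nontrivial transitive $\Omega^+_{2m}(2)$-set. Apply the last assertion of Lemma 6 to the nontrivial constituents of $\mathbf C[Y']$. The proportion of fixed points is at most $1/|Y'|+1/4+o(1)=1/4+o(1)$ as $m\to\infty$.

So $\mu_X(g)\ge3/4-o(1)$ for every $G$-set $X$ whose orbits have at least three points. Inequality (1) then forces $\theta\le2/3+o(1)$. ∎
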